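\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\newcommand{\C}{{\mathbb C}}
\newcommand{\E}{{\mathbf E}}
\newcommand{\pcal}{\mathcal{P}}
\newcommand{\dcal}{\mathcal{D}}
\newcommand{\wt}{\widetilde}
\newcommand{\sm}{\setminus}
\newcommand{\om}{\omega}
\newcommand{\ep}{\varepsilon}
\newcommand{\si}{\sigma}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Cap}{\operatorname{cap}}
\newcommand{\Lloc}{L^1_{\rm loc}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\phi}{\varphi}

\newtheorem{theo}{{\sc Theorem}}
\newtheorem{lem}[theo]{{\sc Lemma}}
\newtheorem{prop}[theo]{{\sc Proposition}}
\newtheorem{cor}[theo]{{\sc Corollary}}
\newenvironment{rem}{\medskip\noindent{\it Remark:\/} }{\medskip}

\title[Zeros of random polynomials on continua]
{The rate of equidistribution of zeros of random polynomials on arbitrary continua}
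\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider Gaussian random polynomials of degree $N$ built from the
orthonormal polynomials of a measure $\mu$ on a plane continuum, or on a finite
union of continua, with no regularity assumption. For $\mu$ in the Szeg\H{o}
class, we show that the expected distribution of zeros equals the equilibrium
measure up to $O(1/N)$ if and only if the entropy of harmonic measure relative
to $\mu$ is a locally integrable function of the base point. On every
rectifiable Jordan curve we also compute the term of order $1/N$. The proofs
rest on a converse of the Bernstein--Walsh inequality, which implies that the
Widom factors of all continua are bounded by an absolute constant.
\end{abstract}

\maketitle

\section*{Introduction}

It has been known since Hammersley \cite{H} that the zeros of
$\sum_{j=0}^N a_jz^j$, with independent standard complex Gaussian coefficients,
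gather on the unit circle as $N\to\infty$. Shiffman and Zelditch
\cite[Theorem~1]{SZ} replaced the monomials by the orthonormal polynomials of a
positive analytic weight on an analytic Jordan curve. They proved that the
expected normalized distribution of zeros is then the equilibrium measure of the
curve, up to an error $O(1/N)$.

The first aim of this paper is to find out when this rate holds if nothing is
assumed about the smoothness of the set or of the measure. The second is to
identify the term of order $1/N$ for every rectifiable curve.

We call a compact set $K\subset\C$ {\it admissible\/} if its complement is
connected and it has finitely many components, none of them a point. Examples are
closed Jordan domains, Jordan arcs and connected filled Julia sets. Let $g$ be the
Green function of $\widehat\C\sm K$ with pole at infinity, extended by $0$ on $K$.
Let $\nu=\frac1{2\pi}\Delta g$ be the equilibrium measure, and let $\om_z$ be the
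harmonic measure of $\widehat\C\sm K$ at $z$.

Let $\mu$ be a finite positive measure on $K$ with infinite support, and let
$P_0,P_1,\dots$ be its orthonormal polynomials. The space $\pcal_N$ of polynomials
of degree at most $N$ carries the Gaussian ensemble
$$f=\sum_{j=0}^Na_jP_j\;,\qquad \wt Z^N_f=\frac1N\sum_{f(z)=0}\delta_z\;,$$
where the $a_j$ are independent standard complex Gaussians. We write $\E^N_\mu$
for its expectation. We are concerned with the estimate
\begin{equation}\label{rate}
\E^N_\mu(\wt Z^N_f)=\nu+O(1/N)\;,
\end{equation}
understood as in \cite{SZ}: the remainder, paired with any fixed
$\phi\in\dcal(\C)$, is $O(1/N)$.

The answer involves the relative entropy
$\Ent(\om|\mu)=\int\log(d\om/d\mu)\,d\om$, which is $+\infty$ unless $\om\ll\mu$.
We define $H:\C\to(-\infty,+\infty]$ by
\begin{equation}\label{H}
H(z)=\Ent(\om_z|\mu)\quad(z\notin K)\;,\qquad
H(z)=\log\sum_{j=0}^\infty|P_j(z)|^2\quad(z\in K)\;.
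\end{equation}
Suppose that $\mu$ lives on $\partial K$, as in the theorem of Shiffman and
Zelditch. Then the first formula is valid in the whole plane
(Proposition~\ref{inside}). Here $\om_z$ is the harmonic measure of the interior
of $K$ when $z$ is an interior point, and $\om_z=\delta_z$ when $z\in\partial K$.

\begin{theo}\label{main}
Let $K$ be admissible and let $\mu$ be as above.
\begin{enumerate}
\item[\rm i)] If $H\in\Lloc(\C)$, then (\ref{rate}) holds, and the remainder is
not $o(1/N)$.
\item[\rm ii)] If (\ref{rate}) holds and $H$ is bounded on some disk, then
$H\in\Lloc(\C)$.
\end{enumerate}
In particular, if $\mu$ satisfies the Szeg\H{o} condition
$\int\log(d\mu/d\nu)\,d\nu>-\infty$, then (\ref{rate}) holds if and only if
$H\in\Lloc(\C)$.
\end{theo}

Examples in \S\ref{examples} show that the boundedness on a disk cannot be omitted
from ii), and that i) is false for general compact sets.

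On a rectifiable curve the remainder has a limit. We denote by
\begin{equation}\label{SN}
S_N(z)=\sum_{j=0}^N|P_j(z)|^2
=\max\Big\{|p(z)|^2:\ p\in\pcal_N,\ \int|p|^2d\mu=1\Big\}
\end{equation}
the partial Szeg\H{o} kernel on the diagonal.

\begin{theo}\label{rect}
Let $K=\overline\Omega$, where $\partial\Omega$ is any rectifiable Jordan curve.
Then
\begin{equation}\label{szego}
\log S_N(z)-2Ng(z)\to H(z)\qquad\mbox{for every }z\in\C\;.
\end{equation}
If $H\in\Lloc(\C)$, then
\begin{equation}\label{second}
\E^N_\mu(\wt Z^N_f)=\nu+\frac{\Delta H}{4\pi N}+o(1/N)\;.
\end{equation}
If $\mu$ lives on $\partial\Omega$ and has absolutely continuous part
$\rho\,|dz|$, then $H\in\Lloc(\C)$ if and only if
$z\mapsto\int\log^+(1/\rho)\,d\om_z$ is locally integrable. In particular,
(\ref{second}) holds for every integrable weight $\rho$ that is bounded away from
zero.
\end{theo}

Theorem~\ref{main} also decides the case of polynomials orthonormalized over the
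interior of a domain.

\begin{cor}\label{area}
Let $\mu$ be area measure on a bounded domain $\Omega$, and let $K$ be the
polynomial hull of $\overline\Omega$. Then (\ref{rate}) fails.
\end{cor}

Thus the remainder stated for this ensemble in \cite[Theorem~2]{SZ} needs
correction, although the limit $\nu$ is right. For the disk the true order is
$(\log N)/N$; see \S\ref{interior}.

The proof in \cite{SZ} uses Szeg\H{o}'s asymptotic formula for $P_j$, which is not
available here. We replace it by a converse of the Bernstein--Walsh inequality
$|p(z)|\le\|p\|_K\,e^{Ng(z)}$, $p\in\pcal_N$, where $\|\cdot\|_K$ is the supremum
norm on $K$.

\begin{theo}\label{BW}
Let $K$ be admissible. There is a constant $C$ such that for all $N\ge0$ and all
$z\in\C$,
$$\max\{|p(z)|:\ p\in\pcal_N,\ \|p\|_K\le1\}\ \ge\ C^{-1}e^{Ng(z)}\;.$$
Consequently, for each $N$ there is a monic polynomial $T$ of degree $N$ with
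$\|T\|_K\le C\,\Cap(K)^N$. If $K$ is connected, then $C$ is an absolute constant.
\end{theo}

We close the introduction with a comparison to earlier work. Convergence to $\nu$
without a rate is known in great generality. It was extended to Bernstein--Markov
measures by Bloom \cite{Bl}, and to regular measures and non-Gaussian coefficients
by Bloom--Dauvergne \cite{BD} and Dauvergne \cite{Da}, who found the optimal
conditions on the coefficients. Marinescu and Vu \cite{MV} obtained the rate
$O((\log N)/N)$ for piecewise smooth sets, in any dimension. The limit
(\ref{szego}) is a form of Szeg\H{o}'s theorem. That theorem has been proved under
various additional conditions on the curve or its conformal map; see
\cite{Ge,Su,Wi,BEZ}. We know of no earlier proof for all rectifiable curves.

The least value of $\|T\|_K/\Cap(K)^N$ over monic $T$ of degree $N$ is the $N$-th
Widom factor of $K$. Widom \cite{Wi} showed that these factors are bounded when the
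components of $K$ are smooth. Boundedness was extended to less regular sets in
\cite{TV,An,AN}. For a general admissible set the best previous bound was
Andrievskii's $O(\log N)$ \cite{An}, and boundedness is listed as an open question
in \cite[\S1.3]{La}. Theorem~\ref{BW} answers that question.

Our construction borrows three things. The polynomial kernels of \S\ref{kernels}
are Dzyadyk's (see \cite{ABD}). The integrals over a level curve that we must
control are of the type which produces the logarithm in \cite{An}. The idea of
damping a Faber polynomial near bad boundary points by a zero-free factor was used
for corners by Mi\~na-D\'{\i}az, Rubin and Wennman \cite{MRW}. The new step is
Lemma~\ref{crowd}, which provides a damping factor of bounded cost for every
continuum.

We have no positive result for sets with infinitely many components. Even the
boundedness of Widom factors for Parreau--Widom sets in $\C$ remains open
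\cite{Ba}. We also do not treat the scaling limits of the zero correlations.

\section{Polynomials of maximal growth}\label{growth}

In this section we prove Theorem~\ref{BW} together with a weighted version of it.
In \S\S\ref{level}--\ref{kernels} the set $K$ is connected, and $c,C$ denote
positive absolute constants.

\subsection{Distortion along a level curve}\label{level}

Let $\Phi$ map $\widehat\C\sm K$ conformally onto $\{|w|>1\}\cup\{\infty\}$, with
$\Phi(\infty)=\infty$, so that $g=\log|\Phi|$. Put $\Psi=\Phi^{-1}$ and
$d(z)=\dist(z,K)$. Koebe's one-quarter theorem, applied to $\Psi$ and to $\Phi$,
gives
\begin{equation}\label{koebe}
\tfrac14(|w|-1)|\Psi'(w)|\le d(\Psi(w))\le4(|w|-1)|\Psi'(w)|\;.
\end{equation}
Suppose that $w$ and $w'$ are joined by a path with $\int|dw|/(|w|-1)=L$. If $s$
is arclength on the image path, then $\int ds/d\le4L$ and $d\le d(\Psi(w))+s$.
Hence
\begin{equation}\label{path}
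d(\Psi(w'))\le d(\Psi(w))+|\Psi(w')-\Psi(w)|\le e^{4L}d(\Psi(w))\;.
\end{equation}

Fix an integer $n\ge1$. For $\tau\ge1$ we write
$$\zeta_\tau(\theta)=\Psi\big((1+\tau/n)e^{i\theta}\big)\;,\qquad
\zeta(\theta)=\zeta_1(\theta)\;,\qquad \si(\theta)=d(\zeta(\theta))\;,$$
and we let $\Gamma$ be the curve traced by $\zeta$. We often omit the argument
$\theta$. From (\ref{koebe}), and from (\ref{path}) on radial segments, we get
\begin{gather}
|\zeta_\tau'|\le4(1+n/\tau)\,d(\zeta_\tau)\;,\qquad|\zeta'|\le8n\si\;,\label{speed}\\
\si+|\zeta_\tau-\zeta|\le\tau^4\si\;,\qquad
\tau^{-4}\si\le d(\zeta_\tau)\le\tau^4\si\;.\label{radial}
\end{gather}
For $|t|\le\pi$, consider the path that goes out to radius $1+1/n+|t|$, turns
through the angle $t$, and comes back. It has $L\le2\log(1+n|t|)+1+\pi$, so
\begin{equation}\label{angular}
\si(\theta+t)\le\si(\theta)+|\zeta(\theta+t)-\zeta(\theta)|
\le C(1+n|t|)^8\si(\theta)\;.
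\end{equation}
By periodicity this holds for all real $t$.

\begin{lem}\label{packing}
For all $z\in\C$ and $s>0$,
$$n\int_0^{2\pi}\frac{\si^2\,d\theta}{(s+\si+|\zeta-z|)^3}\le\frac Cs\;.$$
\end{lem}

\begin{proof}
The map $(\tau,\theta)\mapsto x=\zeta_\tau(\theta)$ is injective on
$[1,2]\times[0,2\pi)$. By (\ref{koebe}) and (\ref{radial}), its Jacobian is at
least $cn\si^2$, and $|x-z|\le15\si+|\zeta-z|$. The left side is therefore at most
$C\int_\C(s+|x-z|)^{-3}dA(x)\le C/s$, where $dA$ is area measure.
\end{proof}

\subsection{The damping function}

We put $M=203$; no attempt is made to optimize exponents. A point $z$ is
{\it separated\/} from $\Gamma$ if $|\zeta(\theta)-z|\ge\si(\theta)/2$ for all
$\theta$. Every point of $K$ is separated from $\Gamma$. So is every point with
$g(z)>3/n$, since Harnack's inequality gives $g\le3g(\zeta)\le3/n$ on the disk of
radius $\si/2$ about $\zeta$.

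For a closed interval $I$ with $1/n\le|I|\le2\pi$ and for $\theta\in I$, we define
$$b_I(\theta)=\max_{\theta'\in I}\ \frac{\si(\theta)}{\si(\theta')}
\left(1+\frac{|\zeta(\theta)-\zeta(\theta')|}{\si(\theta)}\right)^{-200}\ \ge1\;.$$
This is large when a nearby part of $\Gamma$ lives on a much finer scale than
$\zeta(\theta)$ does. We show that this seldom happens, and that $1/b_I$ provides
enough damping.

\begin{lem}\label{crowd}
{\rm i)} For $T\ge1$, we have $|\{\theta\in I:b_I(\theta)>T\}|\le CT^{-1/200}|I|$.
In particular, $\int_I\log b_I\,d\theta\le C|I|$.

{\rm ii)} If $z$ is separated from $\Gamma$, then
$$n\int_I\frac1{b_I}\left(\frac\si{|\zeta-z|}\right)^Md\theta\le C\;.$$
\end{lem}

\begin{proof}
i) For an integer $k\ge0$ put $\tau=2^{k/50}$. Let $X_k$ be the set of
$\theta\in I$ for which some $\theta'\in I$ satisfies
\begin{equation}\label{Xk}
\si(\theta')\le\tau^{-50}\si(\theta)\;,\qquad
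|\zeta(\theta)-\zeta(\theta')|\le2\tau^{1/4}\si(\theta)\;.
\end{equation}
Suppose that $b_I(\theta)>T$. Take a maximizing $\theta'$, and choose $k$ with
$2^k\le\si(\theta)/\si(\theta')<2^{k+1}$. Then $2^{k+1}>T$ and $\theta\in X_k$. So
it is enough to prove that
$$|X_k|\le C\tau^{-1/4}|I|\;.$$

We may assume that $\tau\ge2$ and $X_k\ne\emptyset$. Then (\ref{angular}) gives
$\tau^{50}\le C(n|I|)^8$, and so $\tau^6\le Cn|I|$. Let $\gamma$ be the arc
$\zeta_\tau(I)$ and let $\ell$ be its length. By (\ref{speed}),
\begin{equation}\label{qh}
\int_\gamma\frac{|dx|}{d(x)}\le\frac{Cn|I|}\tau\;.
\end{equation}
Let $\theta\in X_k$, let $\theta'$ be as in (\ref{Xk}), and put
$x_0=\zeta_\tau(\theta')\in\gamma$. Below, $\zeta$ and $\si$ are evaluated at
$\theta$. By (\ref{radial}),
$$|x_0-\zeta|\le3\tau^{1/4}\si\;,\qquad
\ell\ge d(\zeta_\tau(\theta))-d(x_0)\ge(\tau^{-4}-\tau^{-46})\si
\ge\tfrac12\tau^{-4}\si\;.$$

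First let $\si\le\ell$. Then $\gamma$ has a subarc of length $\si$ containing
$x_0$. On this subarc $|x-\zeta|\le4\tau^{1/4}\si$ and $d(x)\le5\tau^{1/4}\si$.
Hence
$$1\le C\tau^{3/4}\int_\gamma\frac{\si^2\,|dx|}{(d(x)+\si+|\zeta-x|)^3}\;.$$
We integrate in $\theta$, apply Lemma~\ref{packing} with $s=d(x)$, and use
(\ref{qh}). This shows that these $\theta$ have measure at most
$C\tau^{-1/4}|I|$.

Now let $\si>\ell$. Fix one point $x_1\in\gamma$, independent of $\theta$. Then
$|x_1-\zeta|\le4\tau^{1/4}\si$, and
$$\frac{\si^2}{(\ell+\si+|\zeta-x_1|)^3}\ge\frac c{\tau^{3/4}\si}
\ge\frac c{\tau^5\ell}\;.$$
By Lemma~\ref{packing} with $s=\ell$, these $\theta$ have measure at most
$C\tau^5/n\le C|I|/\tau$.

ii) Let $\theta'\in I$ minimize $|\zeta(\theta')-z|$, and call the minimum $s$.
Then $\si(\theta')\le2s$. For $\theta\in I$ put $r=|\zeta-z|$, so that
$r\ge\max(s,\si/2)$ and $|\zeta-\zeta(\theta')|\le2r$. Using $\theta'$ in the
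definition of $b_I$, we obtain
$$\frac1{b_I}\Big(\frac\si r\Big)^{M}\le
\frac{2s}\si\Big(\frac{4r}\si\Big)^{200}\Big(\frac\si r\Big)^{203}
\le\frac{Cs\,\si^2}{(s+\si+r)^3}\;.$$
Lemma~\ref{packing} completes the proof.
\end{proof}

\begin{lem}\label{damp}
Suppose that $g(z_0)>3/n$. There is a function $h$, holomorphic outside $\Gamma$
and at $\infty$, with $|h|\le1$ and $|h(z_0)|\ge c$, whose boundary values satisfy
\begin{equation}\label{hbound}
n\int_0^{2\pi}|h(\zeta)|\left(\frac\si{|\zeta-z|}\right)^Md\theta\le C
\qquad\mbox{for all $z$ separated from }\Gamma\;.
\end{equation}
\end{lem}

\begin{proof}
Write $\Phi(z_0)=(1+1/n)re^{i\theta_0}$ and $\eta=\min(1,r-1)$, so that
$\eta\ge1/n$. For $k\ge0$ let
$I_k=\{\theta:|\theta-\theta_0|\le\min(2^k\eta,\pi)\}$, and put
$I_{-1}=\emptyset$. Let $h$ be the outer function in the exterior of $\Gamma$ with
$$|h(\zeta(\theta))|=2^{-k}/b_{I_k}(\theta)\qquad
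\mbox{for }\theta\in I_k\sm I_{k-1}\;.$$
Summing Lemma~\ref{crowd}\,ii) over $k$ gives (\ref{hbound}). The Poisson kernel
at $z_0$ is at most $C\eta/(\eta^2+|\theta-\theta_0|^2)$, and hence at most
$C2^{-k}/|I_k|$ on $I_k\sm I_{k-1}$. By Lemma~\ref{crowd}\,i),
$-\log|h(z_0)|\le C\sum_k2^{-k}(k+1)\le C$.
\end{proof}

\subsection{Dzyadyk's kernel}\label{kernels}

Let $J(t)=c_n\big(\sin(nt/2)/\sin(t/2)\big)^{20}$, normalized so that
$\int_{-\pi}^\pi J\,dt=1$. This Jackson kernel is a trigonometric polynomial of
degree less than $10n$, and $0\le J(t)\le Cn(1+n|t|)^{-20}$ for $|t|\le\pi$. For
$z\in K$ we set
\begin{equation}\label{q}
q_\theta(z)=\int_{-\pi}^\pi J(t)\,
\frac{\zeta(\theta+t)-\zeta(\theta)}{\zeta(\theta+t)-z}\,dt
=1-(\zeta(\theta)-z)\int_{-\pi}^\pi\frac{J(t)\,dt}{\zeta(\theta+t)-z}\;.
\end{equation}

\begin{lem}\label{dz}
The function $q_\theta$ is the restriction to $K$ of a polynomial of degree at most
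$10n$, depending continuously on $\theta$. It satisfies $q_\theta(\zeta)=1$, and
$|q_\theta(z)|\le C\si/|\zeta-z|$ for $z\in K$.
\end{lem}

\begin{proof}
For $z\in K$ and $|w|>1$ we have $(\Psi(w)-z)^{-1}=\sum_{k\ge1}A_k(z)w^{-k}$, where
$A_k$ is a polynomial of degree $k-1$. Integration against $J$ removes the terms
with $k\ge10n$. This gives the assertions about the degree and the value at
$\zeta$. Since $|\zeta(\theta+t)-z|\ge\si(\theta+t)$, inequality (\ref{angular})
at $\theta+t$ yields
$$|\zeta(\theta)-z|\le C(1+n|t|)^8\,|\zeta(\theta+t)-z|\;.$$
Using (\ref{angular}) again for the numerator in (\ref{q}), we get
$$|q_\theta(z)|\le\frac{C\si}{|\zeta-z|}\int_{-\pi}^\pi J(t)(1+n|t|)^{16}dt
\le\frac{C\si}{|\zeta-z|}\;.\qedhere$$
\end{proof}

\subsection{Proof of Theorem \ref{BW}}\label{construct}

Now let $K$ be admissible, with components $K_1,\dots,K_m$. Constants may depend
on $K$ if $m>1$, and are absolute if $m=1$. The same construction will give the
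following weighted statement.

\begin{prop}\label{weighted}
Let $v$ be a real continuous function on $K$ and let $z_0\in\C\sm K$. For all large
$N$ there is $p_N\in\pcal_N$ with
$$|p_N|\le Ce^v\ \mbox{ on }K\;,\qquad
|p_N(z_0)|\ge c\,\exp\Big(Ng(z_0)+\int v\,d\om_{z_0}\Big)\;.$$
The constants $c$ and $C$ do not depend on $v$ or $z_0$.
\end{prop}

Let $A$ be a constant to be chosen, and put $n=\lfloor N/2A\rfloor$. We assume
that $N\ge N_0\ge2A$, so that $N\le4An$. Let $g_j$ and $\Gamma_j$ be the Green
function and the level curve of $K_j$, and let $\Gamma=\bigcup\Gamma_j$. As
$n\to\infty$, the region bounded by $\Gamma_j$ shrinks to $K_j$ and $\max\si\to0$.
We take $N_0$ so large that these regions are disjoint and every point of $K$ is
separated from every $\Gamma_j$. For $m=1$ we simply take $N_0=2A$.

\smallskip
{\it Step 1.} For $\zeta=\zeta(\theta)\in\Gamma_j$ we construct a polynomial
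$Q_\zeta$ with
$$Q_\zeta(\zeta)=1\;,\qquad \deg Q_\zeta\le An-M\;,\qquad
|(\zeta-z)^MQ_\zeta(z)|\le C\si^M\quad(z\in K)\;.$$
If $m=1$, we take $Q_\zeta=q_\theta^M$ and $A=11M$.

If $m>1$, the Bernstein--Walsh inequality for $K_j$ gives
$|(\zeta-z)q_\theta(z)|^M\le C\si^Me^{Bn}$ on $K$, for a constant $B>0$. A function
holomorphic near a compact set with connected complement is approximated there by
polynomials of degree $k$ with an error that decays geometrically in $k$
\cite[\S6.3]{Ra}. Hence there is a polynomial $R_j$ of degree at most $B'n$ such
that $|R_j-1|\le Ce^{-Bn}$ on a fixed neighborhood of $K_j$, and
$|R_j|\le Ce^{-Bn}$ on the other components. We take
$Q_\zeta=q_\theta^MR_j/R_j(\zeta)$ and $A=11M+B'$, increasing $N_0$ so that
$|R_j|\ge1/2$ on $\Gamma_j$.

In both cases $An\le N/2$, so the Bernstein--Walsh inequality for $K$ gives
\begin{equation}\label{Q}
|Q_\zeta(z)|\le C\left(\frac\si{|\zeta-z|}\right)^Me^{Ng(z)/2}\qquad(z\in\C)\;.
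\end{equation}

{\it Step 2.} Extend $v$ to a continuous function on $\widehat\C$ that is harmonic
off $K$; then $v(z_0)=\int v\,d\om_{z_0}$. There is a holomorphic function $G$ on
$\C\sm K$, with a pole of order $N$ at infinity, such that
$$\big|\log|G|-Ng-v\big|\le C\;.$$
For $m=1$ we take $G=\Phi^Ne^{v+i\tilde v}$, where $\tilde v$ is a harmonic
conjugate of $v$. For $m>1$, recall that the period matrix of the harmonic measures
$\om_z(K_1),\dots,\om_z(K_{m-1})$ is invertible. So we can add to $Ng+v$ a
combination of them, with coefficients bounded independently of $N$ and $v$, which
puts the periods of the conjugate function around $K_1,\dots,K_{m-1}$ in
$2\pi\mathbb Z$. The last period then lies in $2\pi\mathbb Z$ too, since all the
periods add up to $2\pi N$.

\smallskip
{\it Step 3.} Suppose that $Ng(z_0)>12A$, so that $g_j(z_0)\ge g(z_0)>3/n$. Let
$h_j$ be given by Lemma~\ref{damp} for $K_j$, and put $F=Gh_1\cdots h_m$. On
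$\Gamma_j$ we have $Ng\le Ng_j\le4A$. Therefore
$$|F|\le Ce^v|h_j|\ \mbox{ on }\Gamma_j\;,\qquad
|F(z_0)|\ge c\,e^{Ng(z_0)+v(z_0)}\;.$$
For $z\notin\Gamma$ we define
\begin{equation}\label{Lambda}
\Lambda(z)=\frac1{2\pi i}\int_\Gamma\frac{F(\zeta)\,Q_\zeta(z)}{\zeta-z}\,d\zeta\;.
\end{equation}
Let $F_+\in\pcal_N$ be the polynomial part of $F$ at infinity. The Cauchy integral
of $F$ over $\Gamma$ equals $F_+$ inside $\Gamma$ and $F_+-F$ outside. Moreover
$(Q_\zeta(z)-1)/(\zeta-z)$ is a polynomial in $z$ of degree less than $N$. Hence
there is $p_N\in\pcal_N$ with
\begin{equation}\label{pN}
p_N=\Lambda\ \mbox{ inside }\Gamma\;,\qquad
p_N=F+\Lambda\ \mbox{ outside }\Gamma\;.
\end{equation}
By (\ref{speed}) and (\ref{Q}),
\begin{equation}\label{key}
|\Lambda(z)|\le Ce^{Ng(z)/2}\sum_{j=1}^m n\int_{\Gamma_j}e^{v(\zeta)}|h_j(\zeta)|
\left(\frac\si{|\zeta-z|}\right)^{M+1}d\theta\;.
\end{equation}
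The points of $K$, and also $z_0$, are separated from each $\Gamma_j$. So
(\ref{hbound}) applies to them, with a spare factor $\si/|\zeta-z|\le2$.

\smallskip
{\it Step 4.} Take $v=0$. Then
$$\|p_N\|_K\le C\;,\qquad|p_N(z_0)|\ge ce^{Ng(z_0)}-Ce^{Ng(z_0)/2}\;.$$
This proves the inequality of Theorem~\ref{BW} at $z_0$ when $N\ge N_0$ and
$Ng(z_0)$ exceeds a suitable constant. If $Ng(z_0)$ does not exceed that constant,
we use $p=1$.

If $N<N_0$, we use $p(z)=((z-a)/\diam K)^N$, where $a\in K$ is farthest from
$z_0$. This suffices because
$$g(z_0)=\int\log|z_0-x|\,d\nu(x)-\log\Cap(K)\le\log\frac{|z_0-a|}{\Cap(K)}\;,$$
and because $\Cap(K)\ge\frac14\diam K$ when $K$ is connected.

Finally, let $z_0\to\infty$ with $N$ fixed. A subsequence of the extremal
polynomials converges to some $p\in\pcal_N$ with $\|p\|_K\le1$. Its coefficient of
$z^N$ has modulus at least $C^{-1}\Cap(K)^{-N}$. Theorem~\ref{BW} is proved.

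\smallskip
{\it Step 5.} Now fix $v$ and $z_0$, and let $N\to\infty$. By (\ref{key}),
$\Lambda(z_0)=O(e^{Ng(z_0)/2})$, which is negligible compared with $F(z_0)$. Choose
$\eta>0$ so that $v(x)\le v(z)+1$ whenever $z\in K$ and $|x-z|\le\eta$. For
$z\in K$, the part of (\ref{key}) with $|\zeta-z|\le\eta$ is at most $Ce^{v(z)}$.
Because of the spare factor, the rest is at most $Ce^{\max v}\eta^{-1}\max\si$,
which tends to $0$. This proves Proposition~\ref{weighted}. \qed

\section{Proof of the rate criterion}

\subsection{Zero distributions}

For fixed $z$, the value $f(z)$ is a complex Gaussian of variance $S_N(z)$. So
$\E^N_\mu\log|f(z)|^2$ differs from $\log S_N(z)$ by a constant. Applying
$\frac1{4\pi}\Delta$, we get the standard formula \cite{EK,SZ}
$$N\,\E^N_\mu(\wt Z^N_f)=\frac1{4\pi}\Delta\log S_N\;.$$
Thus
\begin{equation}\label{uN}
\E^N_\mu(\wt Z^N_f)-\nu=\frac{\Delta u_N}{4\pi N}\;,\qquad
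u_N:=\log S_N-2Ng\;.
\end{equation}

We compare $u_N$ with $H$ by means of the Donsker--Varadhan formula
\cite[Lemma~6.2.13]{DZ}. For a probability measure $\om$ and a finite positive
measure $\mu$ on a compact set, it states that
\begin{equation}\label{DV}
\Ent(\om|\mu)=\sup_{v\ \rm continuous}\Big(\int v\,d\om-\log\int e^v\,d\mu\Big)\;.
\end{equation}

\begin{prop}\label{sandwich}
There is a constant $C_0$, depending only on $K$ and $\mu(K)$, such that on all of
$\C$,
$$-C_0\le u_N\le H\;,\qquad\liminf_{N\to\infty}u_N\ge H-C_0\;.$$
\end{prop}

\begin{proof}
The bound $u_N\ge-C_0$ follows from Theorem~\ref{BW} and (\ref{SN}). On $K$, the
sequence $u_N$ increases to $H$ by definition.

Let $z\notin K$ and $p\in\pcal_N$. The function $\log|p|^2-2Ng$ is subharmonic on
$\widehat\C\sm K$. Applying (\ref{DV}) with $v=\log(|p|^2+\ep)$ and letting
$\ep\to0$, we find that
\begin{equation}\label{jensen}
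\log|p(z)|^2-2Ng(z)\le\int\log|p|^2d\om_z\le\Ent(\om_z|\mu)+\log\int|p|^2d\mu\;.
\end{equation}
Hence $u_N(z)\le H(z)$. On the other hand, Proposition~\ref{weighted} applied to
$v/2$ gives
$$\liminf_{N\to\infty}u_N(z)\ge\int v\,d\om_z-\log\int e^v\,d\mu-C_0$$
for every continuous $v$. We take the supremum over $v$.
\end{proof}

\begin{prop}\label{inside}
If $\mu$ lives on $\partial K$, then $H(z)=\Ent(\om_z|\mu)$ also for $z\in K$.
\end{prop}

\begin{proof}
Inequality (\ref{jensen}) remains valid for $z\in K$, and gives
$H(z)\le\Ent(\om_z|\mu)$. Conversely, let $v$ be continuous on $\partial K$. By the
Walsh--Lebesgue theorem \cite[II.3]{Ga}, there is a polynomial $r$ with
$|2\Re r-v|<\ep$ on $\partial K$. A Taylor polynomial $p$ of $e^r$ satisfies
$|\log|p|^2-2\Re r|<\ep$ on $K$. Since $\Re r(z)=\int\Re r\,d\om_z$, we get
$$H(z)\ge\log|p(z)|^2-\log\int|p|^2d\mu\ge\int v\,d\om_z-\log\int e^vd\mu-4\ep\;.$$
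Now apply (\ref{DV}).
\end{proof}

\subsection{The general case}\label{general}

We prove Theorem~\ref{main}. If $H\in\Lloc$, then $u_N$ is bounded in $\Lloc$ by
Proposition~\ref{sandwich}, and (\ref{rate}) follows from (\ref{uN}).

To see that the rate is exact, we use the identity
$$\frac14\Delta\log S_N(z)=\frac1{S_N(z)}
\max\Big\{|p'(z)|^2:\ p\in\pcal_N,\ p(z)=0,\ \int|p|^2d\mu=1\Big\}\;,$$
which follows by differentiating $S_N=\sum|P_j|^2$. Taking $p(x)=(x-z)r(x)$ with
$r\in\pcal_{N-1}$, we see that the right side is at least
$$\frac{S_{N-1}(z)}{S_N(z)\,\max_{x\in K}|x-z|^2}\ \ge\
\frac{e^{-C_0-H(z)-2g(z)}}{\max_{x\in K}|x-z|^2}\;.$$
This bound is independent of $N$ and positive almost everywhere. Let $\phi\ge0$ be
a nonzero test function supported off $K$. Then $(\nu,\phi)=0$, while
$(\E^N_\mu(\wt Z^N_f),\phi)\ge c_\phi/N$ with $c_\phi>0$. This proves i).

For ii), suppose that $H$ is bounded on a disk $B$. Let $\chi\ge0$ be any test
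function that is radial about the center of $B$. Let $\chi_0\ge0$ be a radial test
function supported in $B$ with the same integral. The logarithmic potential of
$\chi-\chi_0$ is smooth, and it has compact support by Newton's theorem. Testing
(\ref{rate}) against it gives
\begin{equation}\label{radialtest}
\int u_N\chi\,dA=\int u_N\chi_0\,dA+O(1)\;.
\end{equation}
The right side is bounded, since $-C_0\le u_N\le H$ on $B$. By Fatou's lemma and
Proposition~\ref{sandwich}, $\int H\chi\,dA<\infty$. Thus $H\in\Lloc$.

Finally, on a closed disk disjoint from $K$, Harnack's inequality gives
$C^{-1}\nu\le\om_z\le C\nu$. Writing $\mu'=d\mu/d\nu$, we get
$H(z)\le\log C+C\int\log^+(1/\mu')\,d\nu$ there. So the Szeg\H{o} condition makes
$H$ bounded on a disk. \qed

\begin{rem}
Here is an example without rectifiability. Let $\partial K$ be a quasicircle, such
as the von Koch snowflake, and let $\mu=\nu+\om_a$ with $a$ inside the curve. Then
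$H(z)$ is at most the hyperbolic distance from $z$ to $\infty$ or to $a$. This is
$O(1+\log^+(1/\dist(z,\partial K)))$. It is locally integrable, since a quasicircle
has Minkowski dimension less than $2$. Hence (\ref{rate}) holds.
\end{rem}

\subsection{The interior case}\label{interior}

In Corollary~\ref{area}, $\mu$ gives no mass to $\partial K$, so $H=\infty$ off
$K$. By the mean value inequality, $H$ is locally bounded in $\Omega$. The
corollary therefore follows from Theorem~\ref{main}\,ii). \qed

For the unit disk one can check this directly. There
$S_N(z)=\frac1\pi\sum_{k=0}^N(k+1)|z|^{2k}$, so
$u_N-(\log N){\bf 1}_{\{|z|>1\}}$ is bounded in $\Lloc$. By (\ref{uN}),
$$\big(\E^N_\mu(\wt Z^N_f)-\nu,\phi\big)
=-\frac{\log N}{2N}\int\frac{\partial\phi}{\partial r}\,d\nu+O(1/N)\;.$$

\subsection{Two circular ensembles}\label{examples}

The first example satisfies (\ref{rate}) although $H=\infty$ almost everywhere. We
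use standard facts on orthogonal polynomials on the circle from
\cite[Chapters 1--2]{Si}. Let $K$ be the closed unit disk. Let $\mu$ be the
probability measure on the circle with Verblunsky coefficients $\alpha_k=1/2$ for
$k=2,4,8,\dots$, and $\alpha_k=0$ otherwise. Since $\sum|\alpha_k|^2=\infty$, the
Szeg\H{o} condition fails, and $H=\infty$ off the circle.

Let $\pi_k$ be the monic orthogonal polynomials, let $\pi_k^*$ be their reversals,
and put $\beta_k=\pi_k/\pi_k^*$. In the disk we have $|\beta_k|\le1$ and
$\pi_{k+1}^*=\pi_k^*(1-\alpha_kz\beta_k)$. Also $\beta_{k+1}=z\beta_k$ when
$\alpha_k=0$. Hence $|z\beta_{2^j}|\le|z|^{2^{j-1}}$, and the Christoffel--Darboux
formula gives
$$u_N(z)-u_N(0)\le\log\frac{4\,|\pi_{N+1}^*(z)|^2}{3(1-|z|^2)}
\le\log\frac4{3(1-|z|^2)}+\sum_{j\ge0}|z|^{2^j}\qquad(|z|<1)\;.$$
The right side is integrable over the disk. The left side is subharmonic and
vanishes at $0$, so it is bounded in $L^1$ of the disk. Reversal is an isometry of
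$\pcal_N$, so $u_N(1/\bar z)=u_N(z)$. Thus $u_N-u_N(0)$ is bounded in $\Lloc(\C)$,
and (\ref{rate}) holds.

The second example shows that Theorem~\ref{main}\,i) needs a restriction on $K$.
Let $K$ consist of the closed unit disk and the points $x_j=1+1/j$, $j\ge1$, and let
$$\mu=\frac{d\theta}{2\pi}+\sum_j2^{-j}\delta_{x_j}\;.$$
Then $g=\log^+|z|$, and $H\in\Lloc$ because $\mu\ge d\theta/2\pi$. Suppose that
$p_N\in\pcal_N$ has norm one in $L^2(\mu)$. The functions $z^{-N}p_N$ are bounded
in the Hardy space of $\{|z|>1\}$ and tend to $0$ at each $x_j$. The $x_j$ violate
the Blaschke condition, so these functions tend to $0$ locally uniformly. Hence
$u_N\to-\infty$ locally uniformly in $\{|z|>1\}$, while $u_N$ stays locally bounded
in $\{|z|<1\}$. Then (\ref{radialtest}) fails for radial $\chi$ and $\chi_0$
supported in these two regions, and so (\ref{rate}) fails.

\section{The second term on a rectifiable curve}

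In this section we prove Theorem~\ref{rect}. The main task is to remove the
constant $C_0$ from the lower limit in Proposition~\ref{sandwich}. We keep the
notation of \S\ref{growth}, with $m=1$, $A=11M$ and $n=\lfloor N/2A\rfloor$.

\subsection{Regular boundary points}

The map $\Psi$ extends to a homeomorphism of $\{|w|\ge1\}$ onto $\C\sm\Omega$. By
the theorem of F.~and M.~Riesz \cite[Chapter~3]{Du}, $\Psi(e^{i\theta})$ is
absolutely continuous and has a nonzero derivative almost everywhere. We call
$\theta_0$ {\it regular\/} if the derivative exists there and is nonzero. For such
$\theta_0$ put
$$w_0=e^{i\theta_0}\;,\qquad z_*=\Psi(w_0)\;,\qquad
\kappa(w)=\frac{\Psi(w)-z_*}{w-w_0}\;.$$
The function $\kappa$ belongs to the Hardy space of exponent $1/2$ in the exterior
disk, and its boundary values are continuous. By Smirnov's theorem
\cite[Theorem~2.11]{Du} it is bounded. So it is the Poisson integral of its
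boundary values, and is continuous on $\{|w|\ge1\}\cup\{\infty\}$. It has no zeros
there, since $\Psi$ is injective and $\kappa(w_0)\neq0$.

Let $w=(1+1/n)e^{i(\theta_0+t)}$ with $|t|\le\pi$, and let $\zeta$ and $\si$ be
evaluated at $\theta_0+t$. We have the identity
$$\Psi(w)-\Psi(w')=(w-w')\kappa(w)+(w'-w_0)\big(\kappa(w)-\kappa(w')\big)\;.$$
Taking $w'=w_0$ and $w'=w/|w|$, we obtain
\begin{equation}\label{global}
c(|t|+1/n)\le|\zeta-z_*|\le C(|t|+1/n)\;,\qquad\si\le C/n+o(1)|t|\;,
\end{equation}
uniformly in $t$ as $n\to\infty$. Here the constants depend on $\theta_0$. If
$n|t|$ stays bounded, then uniformly
\begin{equation}\label{local}
\frac{\zeta-z_*}{w-w_0}\to\kappa(w_0)\;,\qquad\Psi'(w)\to\kappa(w_0)\;,\qquad
n\si\to|\kappa(w_0)|\;.
\end{equation}
The second limit follows from Cauchy's estimate. For the third, note that a
boundary point $\Psi(w')$ nearest to $\zeta$ has $w'-w_0=O(1/n)$. For all such
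$w'$, the identity gives $\zeta-\Psi(w')=\kappa(w_0)(w-w')+o(1/n)$.

Let $b=b_{[0,2\pi]}$, regarded as a periodic function. Let $h$ be the outer function
in the exterior of $\Gamma$ with $|h(\zeta)|=1/b$ and $h(\infty)>0$. By
Lemma~\ref{crowd}\,ii), it satisfies (\ref{hbound}).

\begin{lem}\label{hone}
As $n\to\infty$, we have $\int_0^{2\pi}|h(\zeta)-1|\,d\theta\to0$, and $h\to1$
pointwise off $K$.
\end{lem}

\begin{proof}
Let $\theta_0$ be regular, and consider the term $\theta'=\theta_0+t$ in the
maximum defining $b(\theta_0)$. By (\ref{global}),
$|\zeta(\theta_0+t)-\zeta(\theta_0)|\ge c|t|-C/n$ and $\si(\theta_0)\le C/n$. By
(\ref{angular}), this term is therefore at most $C(1+n|t|)^{-192}$. For bounded
$n|t|$ it is at most $1+o(1)$, by (\ref{local}). Hence $b\to1$ almost everywhere.

By Lemma~\ref{crowd}\,i), the functions $\log b$ are uniformly integrable. So
$\int\log b\,d\theta\to0$, that is, $h(\infty)\to1$. Since $|h|\le1$,
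$$\frac1{2\pi}\int_0^{2\pi}|h(\zeta)-1|^2d\theta\le2-2h(\infty)\to0\;,$$
and both assertions follow.
\end{proof}

\subsection{Boundary values of the trial polynomials}

Let $v$ be continuous on $K$ and equal to $\Re V(1/\Phi)$ on $\partial\Omega$, for
some polynomial $V$. Such functions are dense among the real continuous functions
on $K$. Define $p_N$ by (\ref{Lambda})--(\ref{pN}) with
$$F=\Phi^Ne^{V(1/\Phi)}\,h\;.$$
Fix $z_0\notin K$. Step~5 of \S\ref{construct} and Lemma~\ref{hone} show that, for
large $N$,
\begin{equation}\label{trial}
|p_N|\le C_1e^v\ \mbox{ on }K\;,\qquad
|p_N(z_0)|=(1+o(1))\exp\Big(Ng(z_0)+\int v\,d\om_{z_0}\Big)\;,
\end{equation}
where $C_1$ is an absolute constant.

\begin{lem}\label{ae}
Every sequence of degrees $N\to\infty$ has a subsequence along which
$|p_N|\to e^v$ almost everywhere with respect to $\nu$.
\end{lem}

\begin{proof}
For a positive integer $T$, let
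$$\ep_T(\theta_0)=n\int_{|t|\le T/n}|h(\zeta(\theta_0+t))-1|\,dt\;.$$
By Lemma~\ref{hone}, $\ep_T\to0$ in $L^1(d\theta_0)$. We pass to a subsequence along
which $\ep_T\to0$ almost everywhere, for every $T$. Fix a regular $\theta_0$ at
which this holds. We split the integral (\ref{Lambda}) for $p_N(z_*)$ at $|t|=T/n$,
where $\theta=\theta_0+t$.

For $|t|>T/n$, (\ref{global}) gives $\si/|\zeta-z_*|\le C/T+o(1)$. By the spare
factor in (\ref{key}), this range contributes $O(1/T)+o(1)$.

For $|t|\le T/n$, the factor multiplying $h\,dt$ is $O(n)$. So, with an error
$o(1)$, we may replace $h$ by $1$ and $V(1/\Phi)$ by $V(1/w_0)$. By (\ref{local}),
$$\frac{d\zeta}{\zeta-z_*}=(1+o(1))\frac{dw}{w-w_0}\;.$$
Let $q^0_\theta$ be the polynomial (\ref{q}) for the unit disk, with the same $n$.
We claim that $q_\theta(z_*)=q_\theta^0(w_0)+o(1)$ uniformly in this range. Indeed,
call the variable of integration in (\ref{q}) $t'$. By (\ref{angular}), the
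quotients in the two integrals are at most $C(1+n|t'|)^8$. By (\ref{local}), their
difference tends to $0$ uniformly when $n|t'|$ is bounded. The claim follows from
the decay of $J$. Therefore
$$p_N(z_*)=\frac{e^{V(1/w_0)}}{2\pi i}\int_{|t|\le T/n}
\frac{w^Nq_\theta^0(w_0)^M}{w-w_0}\,dw+O(1/T)+o(1)\;.$$

By Lemma~\ref{dz} for the disk, extending this integral to the whole circle
$|w|=1+1/n$ changes it by $O(1/T)$. Now $q^0_\theta(z)$ is a polynomial in $z/w$ of
degree at most $10n$, with coefficients independent of $\theta$, and it equals $1$
at $z=w$. So $(q_\theta^0(z)^M-1)/(w-z)$ is a combination of terms $z^kw^{-k-1}$
with $k<N$. These integrate to zero against $w^Ndw$, and the complete integral
equals $2\pi i\,w_0^N$. Letting $N\to\infty$ and then $T\to\infty$, we conclude
that
$$p_N(z_*)-w_0^Ne^{V(1/w_0)}\to0\;.$$
Since $\nu$ is the image of $d\theta/2\pi$ under $\Psi$, the lemma follows.
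\end{proof}

\subsection{Proof of Theorem \ref{rect}}

On $K$, the limit (\ref{szego}) is the definition of $H$. Let $z_0\notin K$. Write
$\mu=\mu_a+\mu_s$ for the Lebesgue decomposition with respect to $\nu$, and put
$\tilde\mu=\mu_a+C_1^2\mu_s$. By (\ref{trial}), Lemma~\ref{ae} and dominated
convergence,
$$\limsup_{N\to\infty}\int|p_N|^2d\mu\le\int e^{2v}d\tilde\mu\;.$$
Hence, by (\ref{SN}) and (\ref{trial}),
$$\liminf_{N\to\infty}u_N(z_0)\ge\int2v\,d\om_{z_0}-\log\int e^{2v}d\tilde\mu\;.$$
By (\ref{DV}), the supremum of the right side over our dense class of $v$ is
$\Ent(\om_{z_0}|\tilde\mu)$. This equals $H(z_0)$, because $\om_{z_0}\ll\nu$ and so
the singular part does not affect the entropy. Since $u_N\le H$, we have proved
(\ref{szego}).

If $H\in\Lloc$, then $u_N\to H$ in $\Lloc$, by Proposition~\ref{sandwich} and
dominated convergence. Now (\ref{second}) follows from (\ref{uN}).

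It remains to treat measures on $\partial\Omega$. Let $H_0$ be the function
(\ref{H}) for arclength. For $p\in\pcal_N$, we apply Cauchy's formula to $p^2$
inside the curve and to $p^2\Phi^{-2N-1}$ outside. This gives
$$|p(z)|^2e^{-(2N+1)g(z)}\le\frac1{2\pi\dist(z,\partial\Omega)}
\int_{\partial\Omega}|p(x)|^2\,|dx|\;.$$
By (\ref{szego}), $H_0\le g-\log(2\pi\dist(\cdot,\partial\Omega))$. The
$\ep$-neighborhood of a rectifiable curve has area $O(\ep)$, so $H_0\in\Lloc$.

For $z\notin\partial\Omega$, the measure $\om_z$ is absolutely continuous with
respect to arclength. Put $\rho_1=\max(\rho,1)$. Proposition~\ref{inside} gives
$$H(z)=\Ent\big(\om_z\,\big|\,\rho_1|dx|\big)+\int\log^+(1/\rho)\,d\om_z\;.$$
The first term lies between $-\log\int_{\partial\Omega}\rho_1|dx|$ and $H_0(z)$. So
$H$ is locally integrable exactly when the second term is. \qed

\end{document}
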